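\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\PP{\mathbb P}
\def\cO{\mathcal O}
\def\cB{\mathcal B}
\def\cF{\mathcal F}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cX{\mathcal X}
\def\cY{\mathcal Y}
\def\cZ{\mathcal Z}
\def\bw{\mathbf w}
\def\bp{\mathbf p}
\def\ep{\varepsilon}
\def\sm{\mathrm{sm}}

\begin{document}
\title[Hyperbolic embeddings of moduli of polarized varieties]
{Hyperbolic embeddings of moduli spaces of polarized varieties}
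\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be the base, possibly singular, of an algebraic family of polarized
manifolds with semi-ample canonical bundle and quasi-finite moduli map. We prove
that $U$ is hyperbolically embedded in a projective compactification, whatever the
Kodaira dimension of the fibres. This is the property for which Deng, Lu, Sun and
Zuo offered their big Picard theorem as evidence. It implies that holomorphic maps
to $U$ extend holomorphically across normal crossing divisors. Over a normal base
we obtain the same conclusion when the fibres merely have good minimal models,
provided that the family is birationally isotrivial over no curve. The
compactification is built from the Baily--Borel compactification for the fibres of
the Iitaka fibration and from the moduli of stable pairs for its base.
\end{abstract}

\maketitle
\tableofcontents

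\section{Introduction}

Viehweg and Zuo \cite{VZ03} showed that a variety carrying a family of canonically
polarized manifolds with quasi-finite moduli map contains no entire curve. Their
theorem was extended to minimal manifolds of general type by Popa--Taji--Wu
\cite{PTW19}, and to manifolds with semi-ample canonical bundle by Deng
\cite{Den22}. In this last generality, Deng, Lu, Sun and Zuo \cite{DLSZ} proved the
big Picard theorem and algebraic hyperbolicity for the base. They presented both
results as evidence for a stronger property, hyperbolic embeddability. The purpose
of this paper is to prove that property.

Let $d_U$ be the Kobayashi pseudodistance of $U$. Recall that $U$ is
\emph{hyperbolically embedded} in a compactification $\bar U$ if any two distinct
points of $\bar U$ have neighbourhoods $O,O'$ with $d_U(O\cap U,O'\cap U)>0$. We
consider polarized families $(f:V\to U,\cL)$ of manifolds with semi-ample canonical
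bundle and Hilbert polynomial $h$, and their moduli maps $U\to P_h$ to Viehweg's
coarse moduli space \cite{Vie95}.\footnote{As in \cite{Den22}, polarizations are
taken up to numerical equivalence. Any hyperbolicity statement requires this:
otherwise a fixed curve of genus two with a varying line bundle would give a
quasi-finite moduli map on an abelian surface.}

The model for our result is Borel's theorem \cite{Bor72} that a torsion-free
arithmetic quotient of a bounded symmetric domain is hyperbolically embedded in its
Baily--Borel compactification. For other moduli spaces, the closest earlier results
concern consequences of hyperbolic embeddability. Kobayashi hyperbolicity was proved
for effectively parametrized families by To--Yeung \cite{TY15,TY18} when the fibres
are canonically polarized or Ricci-flat, and by Deng \cite{Den22} when they are
minimal of general type. For semi-ample canonical bundles, \cite{Den22} gives
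hyperbolicity modulo a proper subvariety. Shentu \cite{She25} extended the big
Picard theorem to strata of the moduli of stable minimal models.
Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT} constructed Baily--Borel
compactifications of Calabi--Yau moduli spaces and proved Borel's extension theorem
for them. In intermediate Kodaira dimension, finding the compactification is part of
the problem.

\subsection{Hyperbolic embeddability and the big Picard theorem}
Our key technical result makes no assumption on the variation of the family.

\begin{thmx}[Uniform Schwarz lemma]\label{thm:A}
Let $f:V\to U$ be a smooth projective family over a connected variety. Assume that
one of the following holds:
\begin{itemize}
\item[(S)] every fibre has semi-ample canonical bundle;
\item[(G)] $U$ is normal and every fibre has a good minimal model.
\end{itemize}
Then there is a morphism $\Phi:U\to\PP$ to a projective space, with
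$\Phi^*\cO(1)=(\det f_*\omega_{V/U}^\nu)^k$ for some $\nu,k>0$, such that:
\begin{itemize}
\item[(i)] there is a constant $C$ with $|(\Phi\circ\gamma)'(0)|_{FS}\le C$ for
every holomorphic map $\gamma:\D\to U$;
\item[(ii)] if $\Phi$ is constant on an irreducible curve, then the general fibres
of $f$ over this curve are birational to each other.
\end{itemize}
\end{thmx}

The constant in (i) does not degenerate as $\gamma(0)$ goes to infinity in $U$.
This gives our main theorem, whose hypotheses are those of the big Picard theorem
of \cite{DLSZ}.

\begin{thmx}[Hyperbolic embedding]\label{thm:B}
Let $(f:V\to U,\cL)$ be an algebraic family of polarized manifolds with semi-ample
canonical bundle whose moduli map $U\to P_h$ is quasi-finite. Then $U$ is
hyperbolically embedded in a projective compactification $\bar U$.
\end{thmx}

\begin{corx}\label{cor:C}
In the situation of Theorem~\ref{thm:B}, the variety $U$ is Kobayashi hyperbolic,
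and every holomorphic map $\D^p\times(\D^*)^q\to U$ extends to a \emph{holomorphic}
map $\D^{p+q}\to\bar U$. If a sequence of such maps converges locally uniformly to
a map into $U$, then the extensions converge locally uniformly on $\D^{p+q}$.
\end{corx}

\begin{proof}
The first assertion is part of the definition. The others are the theorems of
Kiernan and Noguchi on hyperbolically embedded spaces \cite[II, \S5]{Lan87}.
\end{proof}

In particular, rational functions on $U$ pull back to meromorphic functions on
$\D^{p+q}$ whenever the pull-back is defined. So we recover the big Picard theorem
and the meromorphic extension theorem of \cite{DLSZ} for every compactification.
One cannot ask in Theorem~\ref{thm:B} that $\bar U$ itself be hyperbolic, as the
Legendre family shows. Nor can $\bar U$ be arbitrary: for
$U=(\PP^1\setminus\{0,1,\infty\})^2$, holomorphic extension fails once a boundary
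point of $(\PP^1)^2$ is blown up.

\subsection{Families with non-minimal fibres}
Without minimality, a quasi-finite moduli map is not enough, as one sees by blowing
up a moving point of a K3 surface. The variation has to be measured birationally.

\begin{thmx}\label{thm:D}
Let $f:V\to U$ be a smooth projective family over a normal variety, whose fibres
have good minimal models. Suppose that $U$ contains no curve over which the general
fibres are birational to each other. Then $U$ is hyperbolically embedded in a
projective compactification, and the conclusions of Corollary~\ref{cor:C} hold.
\end{thmx}

\subsection{Outline}
Section~\ref{sec:disk} reduces derivative bounds to finding a sum of pluricanonical
volume forms, negatively twisted from the base, whose mass on the fibres is bounded
above and below. It uses the cyclic covers of \cite{VZ03}, and a chain of curvature
inequalities of the kind used in \cite{TY15,BPW22,Den22}.

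The natural masses grow logarithmically at the boundary, and we must cancel this
growth up to a bounded factor. Section~\ref{sec:hodge} determines the contribution
of the fibres of the Iitaka fibration. It is a product of logarithms of distances
to subvarieties of the Baily--Borel compactification. Here we rely on the
b-semiampleness theorem of the preprint \cite{BFMT}.

Section~\ref{sec:phi} constructs $\Phi$. The moduli part of the canonical bundle
formula gives a linear system on the canonical model, whose general members define
stable pairs. The coordinates of these pairs in their moduli space turn out to be
polynomials on the linear system, and $\Phi$ records the coefficients. For
fibrations over curves, this linear system is the quasimap studied by
Hashizume--Hattori \cite{HH25} and Hattori \cite{Hat26}, and Hattori also draws
positivity from stable pairs. See \cite{FS} for a related use of b-semiampleness.

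Section~\ref{sec:proofA} builds the volume forms, using Viehweg's fibre product
trick, and proves Theorem~\ref{thm:A}. Section~\ref{sec:emb} deduces
Theorems~\ref{thm:B} and~\ref{thm:D}.

\subsection{Notation}
Varieties are reduced, separated and of finite type over $\C$. Families have
connected fibres, and the fibres $X_u$ of $f$ have dimension $n$. We write
$u\lesssim v$ if $u\le Cv$ for a constant $C$, and $u\asymp v$ if also
$v\lesssim u$. An $a$-canonical form $s$ defines a volume form $|s|^{2/a}$. For a
closed algebraic subset $\Sigma$ of a projective variety with a Fubini--Study
distance, we put
\[
\ell_\Sigma=1+|\log\operatorname{dist}(\,\cdot\,,\Sigma)|,\qquad
\ell_\varnothing=1 .
\]

\section{The Viehweg--Zuo construction over a disk}\label{sec:disk}

\begin{prop}\label{prop:schwarz}
Let $\cX\to\D$ be a smooth projective family of $n$-folds. Let
$s_j\in H^0(\cX,\omega_{\cX/\D}^{\nu_j})$, with $\nu_j\geq1$, be countably many
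sections. Let $F:\D\to\C^{M+1}\setminus\{0\}$ be holomorphic and let $\ep>0$.
Suppose that
\[
I(t):=|F(t)|^{2\ep}\sum_j\int_{X_t}|s_j|^{2/\nu_j}\le1\quad\text{on }\D,
\qquad I(0)>0.
\]
Then $|[F]'(0)|_{FS}\le2\,(C_n/I(0))^{1/(2\ep)}$, where $C_n$ depends only on $n$.
\end{prop}

\begin{proof}
We may assume that there are finitely many $s_j$, all nonzero. Put
$\varphi=\ep\log|F|^2$ and $R=3/4$. We work over a neighbourhood of $\{|t|\le R\}$.

\emph{Step 1: the Higgs bundle.} Let $\psi:\cY\to\cX$ be the disjoint union of
projective resolutions of the cyclic covers $\{\zeta^{\nu_j}=s_j\}$. It carries a
K\"ahler form and the tautological section $\zeta$ of $\psi^*\omega_{\cX/\D}$, which
we divide by $\sqrt{\nu_j}$ on the $j$-th cover. The map $\cY\to\D$ is smooth
outside a finite set $T\subset\D$. There we have the Hodge bundle
$E=\bigoplus_kH^{n-k,k}(Y_t)$, the $L^2$ metric on harmonic forms, and the Higgs
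field $\theta$ evaluated on $\partial_t$. The section $\zeta$ defines a section
$e_0$ of $E^{n,0}$ with $e^\varphi|e_0|^2=I$. Put $e_k=\theta^ke_0$.

We claim that $|e_k|$ is bounded near $T$. Consider the sequences
\[
0\to dt\wedge\Omega^{p-1}_{\cX/\D}\to\Omega^p_\cX\to\Omega^p_{\cX/\D}\to0
\]
tensored with $\omega_{\cX/\D}^{-1}$. Starting from the section $1$, their
connecting maps produce classes
$\xi_k\in H^k(\cX,\Omega^{n-k}_{\cX/\D}\otimes\omega_{\cX/\D}^{-1})$. Pull-back
followed by multiplication by $\zeta$ maps these sequences to the untwisted ones on
$\cY$, whose connecting maps give $\theta$. So $e_k$ is the image of $\xi_k$.
Represent $\xi_k$ by a smooth form and lift its coefficients smoothly to
$\Omega_\cX^{n-k}\otimes\omega_{\cX/\D}^{-1}$. We see that $e_k(t)$ is represented
by the restriction to $Y_t$ of a smooth form on all of $\cY$. The fibres have
constant volume and harmonic forms minimize the norm. This proves the claim.

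\emph{Step 2: the maximum principle.} For a holomorphic section $v\neq0$ of $E$,
Griffiths' curvature formula gives
\begin{equation}\label{eq:griffiths}
\partial_t\partial_{\bar t}\log|v|^2\ge\frac{|\theta^*v|^2-|\theta v|^2}{|v|^2}.
\end{equation}
Let $\chi$ be a polynomial with zero set $T$ and with $|\chi|\le1$ on $\D$. For
$\eta>0$ put $u_k=|\chi|^\eta e^\varphi|e_k|^2$. Since
$\langle\theta^*e_k,e_{k-1}\rangle=|e_k|^2$ and $\varphi$ is subharmonic,
\[
\partial_t\partial_{\bar t}\log u_k\ge\frac{u_k}{u_{k-1}}-\frac{u_{k+1}}{u_k}
\qquad\text{where }u_k>0,\ k\ge1 .
\]
Let $P=R^2/(R^2-|t|^2)^2$, so that $\partial_t\partial_{\bar t}\log P=2P$, and let
$M_k=\sup_{|t|<R}u_k/P^k$. Suppose that $k\ge1$ and $M_k>0$. By Step 1 the supremum
is attained at an interior point outside $T$. At that point the last inequality gives
\[
M_k/M_{k-1}\le2k+M_{k+1}/M_k .
\]
As $M_{n+1}=0$, descending induction gives $M_k\le n(n+1)M_{k-1}$. Also $M_0\le1$.
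Let $\eta\to0$. We find that $v=\sum_ke_k$ satisfies $e^\varphi|v|^2\le C_n'$ on
$\{|t|\le\frac12\}\setminus T$.

\emph{Step 3: Jensen's inequality.} We have $|\theta v|\le|v|$. By
\eqref{eq:griffiths} and Step 1, the function $\log|v|^2+|t|^2$ extends
subharmonically across $T$. Its value at $0$ is at least $\log I(0)-\varphi(0)$,
because $I$ is continuous. Writing $\oint$ for the mean over $|t|=\frac12$, we get
\[
\oint\varphi-\varphi(0)\le\tfrac14+\log C_n'-\log I(0).
\]
Choose a linear form $\lambda$ of norm one with $\lambda(F(0))=0$ and
$|\lambda(F'(0))|=|F(0)|\,|[F]'(0)|_{FS}$. The function $\log|\lambda(F(t))/t|$ is
subharmonic, so
$\log|[F]'(0)|_{FS}\le\log2+\oint\log|F|-\log|F(0)|$. The proposition follows.
\end{proof}

\section{The Hodge norm near the Baily--Borel boundary}\label{sec:hodge}

Let $Y$ be a projective manifold and $D$ a simple normal crossing divisor. Suppose
that $Y\setminus D$ carries a smooth projective family of $d$-folds, whose general
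fibre is birational to a variety with canonical singularities and trivial canonical
bundle. Suppose also that the local monodromy on $H^d$ is unipotent. Let $\cF$ be
the canonical extension to $Y$ of the line bundle $H^{d,0}$. It is the moduli part
of the family, so the b-semiampleness theorem reads as follows.

\begin{thm}[{\cite[Theorem 1.5]{BFMT}}]\label{thm:BFMT}
The line bundle $\cF$ is semi-ample.
\end{thm}

For $y\in Y$, let $d+\rho(y)$ be the weight in which the line $F^d$ lies in the
limit mixed Hodge structure at $y$. Put $Y_c=\{\rho\ge c\}$.

\begin{prop}\label{prop:norm}
The sets $Y_c$ are closed and algebraic, and the Hodge norm of a local generator
$\Omega$ of $\cF$ satisfies, locally on $Y$,
\begin{equation}\label{eq:norm}
\|\Omega\|^2\asymp\prod_{c=1}^d\ell_{Y_c}.
\end{equation}
Moreover, $\rho$ is constant on every irreducible curve on which $\cF$ has degree
zero.
\end{prop}

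\begin{proof}
Take local coordinates $z_1,\dots,z_b$ with $D\subset\{z_1\cdots z_b=0\}$, and put
$l_i=-\log|z_i|$. Let $(H,Q)$ be the primitive cohomology of a fibre, and let $N_i$
be the logarithm, possibly zero, of the monodromy around $z_i=0$. By the nilpotent
orbit theorem,
\[
\Omega(z)=\Gamma(z)a(z),\qquad
\Gamma(z)=\exp\Big(\sum_i\frac{\log z_i}{2\pi\sqrt{-1}}N_i\Big),
\]
where $a(z)$ spans the piece $F^d(z)$ of a filtration of $H$ which is holomorphic on
the polydisk. Put $N_I=\sum_{i\in I}N_i$ and $D_I=\{z_i=0,\ i\in I\}$. For
$z\in D_I$, the filtration $F(z)$ underlies a mixed Hodge structure isomorphic to
the limit at $z$, and the $N_i$ with $i\in I$ are morphisms of type $(-1,-1)$.

\emph{Step 1: the weights.} For $z\in D_I$ put
$\rho_I=\max\{p:N_I^pa(z)\ne0\}$. This does not depend on $z$. Indeed, by
strictness, the ranks of the maps induced by $N_I^p$ on the graded pieces of $F(z)$
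add up to the rank of $N_I^p$. They are lower semicontinuous, hence constant. By
strictness again, $N_I^pa(z)\neq0$ if and only if the map induced on
$\mathrm{Gr}_F^d$ is nonzero.

Let $H'(z)$ be the sum of the pieces of Deligne's bigrading at $z$ other than
$\C a(z)$. Let $N$ be a combination of the $N_i$, $i\in I$, with positive
coefficients. Let $W(N)$ be its weight filtration, centred at $0$, and let $p$ be
maximal with $N^pa(z)\ne0$. Kernels and images of morphisms respect the bigrading,
so
\begin{equation}\label{eq:weights}
a(z)\in\ker N^{p+1}\subset W(N)_p,\qquad
W(N)_{p-1}\subset\ker N^p+\operatorname{im}N\subset H'(z).
\end{equation}
Thus $p$ is the weight of $a(z)$ in $W(N)$. Since $W(N)$ does not depend on $N$
\cite{CK82}, we get $p=\rho_I$. Hence every monomial of degree $\rho_I+1$ in the
$N_i$, $i\in I$, kills $a(z)$. In particular $\rho_I$ increases with $I$. Also
$\rho(z)=\rho_I\in[0,d]$ for $I=\{i:z_i=0\}$. So $Y_c$ is locally the union of the
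$D_I$ with $\rho_I\ge c$, and it is algebraic by Chow's theorem.

\emph{Step 2: the estimate.} By symmetry we may work in the sector
$l_1\ge\dots\ge l_b\gg0$. Put $l_{b+1}=1$, $\rho_j=\rho_{\{1,\dots,j\}}$ and
$W^j=W(N_1+\dots+N_j)$. The filtrations $W^j$ have a common splitting
$H=\bigoplus_{\bp\in\mathbb Z^b}H_\bp$. The norm estimates of
\cite[Theorem 5.21]{CKS86} and \cite[Theorems 3.4.1, 3.4.2]{Kas85} state that
\[
\|\Gamma(z)v\|^2\asymp\sum_\bp|v_\bp|^2\prod_j(l_j/l_{j+1})^{p_j}
\qquad\text{uniformly for }v\in H .
\]
Apply this to $v=a(z)$, and compare each term with
$\Pi=\prod_j(l_j/l_{j+1})^{\rho_j}$. If $p_j\le\rho_j$ for all $j$, the term is
$O(\Pi)$. Otherwise let $j$ be the first index with $p_j>\rho_j$. By
\eqref{eq:weights}, $a_\bp$ vanishes on $D_{\{1,\dots,j\}}$. So
$|a_\bp|\lesssim e^{-l_j}$, and the term is $O(e^{-2l_j}l_j^d\,\Pi)=O(\Pi)$.

For the lower bound, \eqref{eq:weights} gives $H_\bp\subset H'(0)$ as soon as
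$p_j<\rho_j$ for some $j$. Since $a(0)\notin H'(0)$, we have $a_\bp(0)\ne0$ for some
$\bp$ with $p_j\ge\rho_j$ for all $j$. Therefore, near the origin,
\[
\|\Omega\|^2\asymp\Pi=\prod_jl_j^{\rho_j-\rho_{j-1}},\qquad\rho_0=0.
\]
For $c\le\rho_b$ we have
$\ell_{Y_c}\asymp\max_{\rho_I\ge c}\min_{i\in I}l_i=l_j$, where $j$ is the first
index with $\rho_j\ge c$. For $c>\rho_b$ we have $\ell_{Y_c}\asymp1$. This proves
\eqref{eq:norm}.

\emph{Step 3: curves of degree zero.} We use the limit metric on a boundary stratum,
as in \cite{GGLR}. Let $C$ be such a curve. By Theorem~\ref{thm:BFMT}, some power
$\cF^m$ has a section $w$ without zeros on $C$. Let $I$ index the components of $D$
containing $C$, and let $C^\circ$ be the complement in $C$ of the other components.
Then $\rho$ has a constant value $p$ on $C^\circ$. For $y\in C^\circ$ put
\[
\phi(y)=\lim_{y'\to y}\big(p\log l(y')-\log\|w(y')\|^{2/m}\big).
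\]
Here $l$ is one of the $l_i$, $i\in I$, and the limit is taken so that $l_i/l\to1$
for all $i\in I$. (If $I$ is empty, then $p=0$ and the first term is omitted.) This
prescription does not depend on the coordinates. We have
\[
\|\Omega\|^2=\Big|Q\Big(\exp\Big(\tfrac{\sqrt{-1}}{\pi}\sum_{i\in I}l_iN_i\Big)a,
\bar a\Big)\Big|.
\]
Replacing $a$ by its restriction to $D_I$ changes this by an exponentially small
amount. By Step 1, $l^{-p}\|\Omega\|^2$ therefore converges locally uniformly to a
constant multiple of $|Q(N_I^pa,\bar a)|$. So $\phi$ exists, and \eqref{eq:norm}
gives
\[
\phi=-\sum_{c>p}\log\ell_{Y_c}+O(1)\quad\text{on }C^\circ .
\]
The function $-\log\|w\|$ is plurisubharmonic, by Griffiths' curvature formula.
Translating the local branches of $C^\circ$ in the directions $z_i$, $i\in I$, we
see that $\phi$ is subharmonic on the normalization of $C^\circ$. It is bounded
above, hence constant. So $C$ does not meet $Y_c$ for $c>p$, while $C\subset Y_p$.
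\end{proof}

For an $m$-canonical form $w$ on a manifold $F$ we write $J(w)=\int_F|w|^{2/m}$. For
a tuple $\bw=(w_0,\dots,w_N)$ we write $|\bw|^2=\sum|w_i|^2$ and
$J(\bw)=\int_F|\bw|^{2/m}$.

\begin{cor}\label{cor:norm}
Let $\cH$ be a line bundle on an irreducible variety $B$, with a function $J$ on its
total space. Suppose that, after a dominant generically finite base change,
$(\cH,J)$ is the bundle of $m$-canonical forms of a smooth projective family whose
fibres have dimension at most $n$, Kodaira dimension zero and good minimal models.
Then, after replacing $(m,\cH)$ by some $(jm,\cH^j)$, there are rational sections
$\bw=(w_0,\dots,w_N)$ of $\cH$ and closed algebraic sets
$\Sigma_1,\dots,\Sigma_n\subset\PP^N$ such that
\begin{equation}\label{eq:J}
J(\bw)\asymp\prod_{c=1}^n\ell_{\Sigma_c}([\bw])
\end{equation}
uniformly on a dense Zariski open subset of $B$.
\end{cor}

\begin{proof}
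Take a Galois extension of $\C(B)$, with group $G$, over which the family and a
resolution of its canonical cover are defined, and over which the monodromy of the
latter is trivial modulo $3$. On a suitable $G$-equivariant smooth projective model
$Y$ we are in the setting above. The bundle $\cF^m$ extends the pull-back of $\cH$
from a dense open set, and $J(\Omega^m)$ is a constant multiple of $\|\Omega\|^2$.
By \eqref{eq:norm}, both this extension and the function $\rho$ are determined by the
growth of $J$ along arcs. So $G$ preserves them.

Let $Y\to Y^*$ be the contraction with connected fibres defined by $\cF$. A power of
$\cF^m$ descends to a very ample bundle on $Y^*/G$. Let $\bw$ be a basis of its
sections, and let $\beta:Y\to\PP^N$ be the corresponding morphism. By
Proposition~\ref{prop:norm}, $\rho$ is constant on the fibres of $\beta$. Hence
$Y_c=\beta^{-1}(\Sigma_c)$ for $\Sigma_c=\beta(Y_c)$. The \L ojasiewicz inequality
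gives $\ell_{Y_c}\asymp\ell_{\Sigma_c}\circ\beta$, and \eqref{eq:J} follows from
\eqref{eq:norm}.
\end{proof}

\section{The compactification via stable pairs}\label{sec:phi}

In this section and the next, $f:V\to U$ is as in Theorem~\ref{thm:A}.

\subsection{Hodge systems}
By the invariance of plurigenera \cite{Siu02}, the sheaves $f_*\omega^a_{V/U}$ are
locally free and commute with base change. For $m$ sufficiently divisible, the
algebra $\bigoplus_{m\mid a}f_*\omega_{V/U}^a$ is generated in degree $m$. This is a
fibrewise condition, and it holds over a resolution of $U$ by \cite{BCHM,FM00}. Let
$g:Z\to U$ be the Proj of this algebra. It is flat, with normal fibres of some
dimension $\kappa$, and $\pi:V\dashrightarrow Z$ restricts to the Iitaka fibration
of each $X_u$. Taking $m\geq2$ sufficiently divisible, we have for $m\mid a$
relatively very ample bundles $L^a$ on $Z$ with $g_*L^a=f_*\omega^a_{V/U}$.

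On the smooth locus $Z^\sm$ of $g$, put $\cH=L^m\otimes\omega_{Z/U}^{-m}$. For
general $z\in Z_u$, the fibre of $\pi$ over $z$ has Kodaira dimension zero and a good
minimal model, and $\cH_z$ is its line of $m$-canonical forms. If $\eta$ is a rational
$a$-canonical form on $Z_u$ and $w$ is a rational section of $\cH$ there, Fubini's
theorem gives
\begin{equation}\label{eq:fubini}
\pi_*|\eta\,w^{a/m}|^{2/a}=J(w)\,|\eta|^{2/a}.
\end{equation}

\begin{defi}
A \emph{Hodge system} consists of sections $w_0,\dots,w_N\in H^0(Z^\sm,\cH)$ and
closed algebraic sets $\Sigma_1,\dots,\Sigma_n\subset\PP^N$ such that $\bw\ne0$ and
\eqref{eq:J} hold almost everywhere on every fibre $Z_u$, with constants independent
of $u$.
\end{defi}

Hodge systems pull back under any base change, and they satisfy $J(\bw)\gtrsim1$.

\begin{prop}\label{prop:system}
After replacing $m$ by a multiple, a Hodge system exists.
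\end{prop}

\begin{proof}
Near a point of $Z^\sm$, take relative coordinates $z$ and a local section $e$ of
$g_*L^m$ which generates $L^m$ at that point. By \eqref{eq:fubini},
$\delta=J(e/dz^m)$ is the density of $\pi_*|e|^{2/m}$. It has three properties.
\begin{itemize}
\item[(1)] It is bounded below on a neighbourhood in $Z$ of a general point of any
$Z_u$. Indeed, $\pi$ is a submersion and $e\ne0$ near a general point of $X_u$.
\item[(2)] It is bounded below on $Z_u$ near a general point of any prime divisor of
$Z_u$. To see this, replace $X_u$ by a good minimal model. Then $\pi$ is a morphism,
and some divisor dominates the given one. Near its general point, $e$ has no zero and
$\pi$ has the form $(x_1^j,x_2,\dots,x_\kappa)$.
\item[(3)] It depends continuously on $u$ in $L^1_{\rm loc}$. Indeed, remove by a
cut-off function a small neighbourhood of the locus where $\pi$ is undefined or not
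submersive. The part removed has uniformly small mass, and the rest has a continuous
push-forward density.
\end{itemize}
If $w_i=\phi_i\,e/dz^m$, then $J(\bw)=|\phi|^{2/m}\delta$. Near a general point of a
divisor, the right side of \eqref{eq:J} grows at most like a power of a logarithm.
So \eqref{eq:J} excludes poles of $\bw$ along any divisor near which $\delta$ is
bounded below.

\emph{Case} (G). Apply Corollary~\ref{cor:norm} to a dense open subset of $Z$. The
resulting sections have no horizontal poles on $Z^\sm$, by (2) on a general fibre.
A vertical prime divisor is a union of fibres, so by (1) they have no vertical poles.
Since $Z^\sm$ is normal, they are regular. Now let $u$ be any point. By (3) there are
general points $u_j\to u$ with $\delta(u_j,z)\to\delta(u,z)<\infty$ for almost all
$z$. Passing to the limit in \eqref{eq:J} shows that $\phi(u,z)\neq0$ and that
\eqref{eq:J} holds at $(u,z)$.

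\emph{Case} (S). Now $\pi$ is a morphism. It is smooth over an open set
$Z^\circ\subset Z^\sm$ which is dense in every fibre of $g$, and hence connected. Its
fibres there are polarized manifolds with torsion canonical bundle. They define a map
from $Z^\circ$ to a connected component $B$ of the coarse moduli space of such pairs
(manifold, ample line bundle) \cite[Theorem 1.13]{Vie95}. These pairs have finite
automorphism groups and unobstructed deformations \cite[Theorem 1.2]{LLP}. So $B$ is
normal and irreducible. After increasing $m$, the bundle $\cH$ comes from a line
bundle on $B$, on which $J^{m/2}$ is a continuous norm.

Apply Corollary~\ref{cor:norm} to $B$. By \eqref{eq:J}, the $w_i$ have neither poles
nor common zeros on $B$, and \eqref{eq:J} holds everywhere by continuity. Pull them
back to $Z^\circ$. By (2), they extend regularly to each fibre of $Z^\sm\to U$. As $U$
is reduced, Cauchy's formula along the fibres shows that they are regular on $Z^\sm$.
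\end{proof}

\subsection{The morphism $\Phi$}
Fix a Hodge system. For $x\in\C^{N+1}$ put $w_x=\sum x_iw_i$. If $w_x$ is not
identically zero on $Z_u$, put
$\Theta_{u,x}=\frac1m\operatorname{div}(w_x|_{Z_u})\ge0$. For $m\mid a$ we then have
isomorphisms
\[
\iota_x:\cO\big(a(K_{Z_u}+\Theta_{u,x})\big)\xrightarrow{\ \sim\ }L^a|_{Z_u},\qquad
\eta\mapsto\eta\,w_x^{a/m}.
\]
Let $T\subset U\times\C^{N+1}$ be the open set where $(Z_u,\Theta_{u,x})$ is klt.

\begin{lem}
The projection $T\to U$ is surjective.
\end{lem}

\begin{proof}
Let $e\in H^0(Z_u,L^m)$. Since $J(\bw)\gtrsim1$, \eqref{eq:fubini} gives
$\int_{Z_u}|e|^{2/m}|\bw|^{-2/m}\lesssim\int_{X_u}|e|^{2/m}<\infty$. As $m\ge2$, the
mean of $|w_x|^{-2/m}$ over the unit sphere is a finite multiple of $|\bw|^{-2/m}$.
So for almost all $x$, the forms $|e/w_x|^{2/m}$ are integrable for all $e$ in a
basis. This is the klt condition.
\end{proof}

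We recall what we need about stable pairs. The stable pairs $(Z,\frac1mD)$, with $D$
an effective integral divisor, of given dimension and volume form a proper
Deligne--Mumford stack with projective coarse space
\cite[Theorems 4.1, 8.2]{Kol23}, \cite{KP17}. Let $\cM$ be its reduction, for
dimension $\kappa$ and the volume of our pairs; it is a point if $\kappa=0$. Let
$g:(\cZ,\Theta)\to\cM$ be the universal family, and put
$\cK^a=\cO(a(K_{\cZ/\cM}+\Theta))$. Let $\cB\subset\cZ$ be the union of
$\operatorname{Supp}\Theta$ and the non-smooth locus of $g$. It contains no component
of any fibre.

The class $g_*(K_{\cZ/\cM}+\Theta)^{\kappa+1}$ is ample on a finite normal cover of
$\cM$ \cite[Theorem 1.2]{PX17}. By the Knudsen--Mumford expansion we can therefore
fix a multiple $\nu$ of $m$ such that $\lambda=\det g_*\cK^\nu$ is ample. We also
require that $\cK^\nu$ be a relatively very ample line bundle whose powers have no
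higher cohomology on the fibres. Fix $k$ and sections
$\tau_0,\dots,\tau_q\in H^0(\cM,\lambda^k)$ which embed the coarse space in $\PP^q$.
Put
\[
\Lambda=\det f_*\omega^\nu_{V/U},\qquad r=\operatorname{rk}f_*\omega^\nu_{V/U}.
\]

The pairs $(Z_u,\Theta_{u,x})$ form a stable family over the reduced base $T$,
because $\iota_x$ makes the relative log canonical divisor $\mathbb Q$-Cartier
\cite[Definition--Theorem 4.7]{Kol23}. Pulling back $\tau_j$ and applying $\iota_x$,
we get regular sections
\[
\tau_j(u,x)\in\Lambda_u^k,\qquad(u,x)\in T,
\]
without common zeros. They are homogeneous of degree $d_0=kr\nu/m$ in $x$.

To study them outside $T$, let $(C,0)$ be a germ of a smooth algebraic curve, and let
$(u,x):C\setminus0\to T$ be a morphism with $x$ regular at $0$. After a finite base
change, the stable family extends over $C$. For $\nu\mid a$, the image of $g_*\cK^a$
under $\iota_x$ is then a lattice $E^a_x$ in the space of rational sections of
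$u^*f_*\omega^a_{V/U}$. It commutes with further base change.

\begin{lem}\label{lem:lattice}
\begin{itemize}
\item[(a)] If $u$ extends to $C\to U$, then $E_x^a\subset u^*f_*\omega^a_{V/U}$.
\item[(b)] For a general constant $x'\in\C^{N+1}$ we have $E^a_x\subset E^a_{x'}$ for
all $a$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\eta$ be a section of $\cK^a$ on the stable model $\cZ_C$, and let $t$ be a
parameter at $0$. The pair $(\cZ_C,\Theta+\cZ_0)$ is log canonical, so
$\eta\,(dt/t)^a$ has a pole of order at most $a$ along any divisor over $\cZ_0$.
Hence, on any other normal model, the relative form $\eta$ has no pole along any
component of the central fibre.

For (a), apply this to $Z\times_UC$. Since $w_x$ is regular at the generic point of
the central fibre, $\eta\,w_x^{a/m}$ is a regular section of $L^a$.

For (b), take after base change a semistable model $\tilde Z\to C$ which resolves the
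generic fibre and on which $[\bw]$ is a morphism. We arrange that $\tilde Z_0$, the
exceptional divisors and the fixed part of the linear system have simple normal
crossings. Let $x'$ be general, and let $\tilde\Theta$ be the closure of the positive
part of the crepant pull-back of $\Theta_{x'}$. By Bertini's theorem,
$(\tilde Z,\tilde\Theta+\tilde Z_0)$ is log smooth, and $w_x/w_{x'}$ is regular at the
generic points of $\tilde Z_0$. The stable model for $x'$ is the relative log
canonical model of this pair. So $s\in E_{x'}^a$ if and only if $s/w_{x'}^{a/m}$ has no
pole along $\tilde Z_0$. For $s=\eta\,w_x^{a/m}$ this holds by the first paragraph.
\end{proof}

Apply (a) with $u$ constant. It shows that $\tau_j(u,\cdot)$ has no poles, so it is a
homogeneous polynomial of degree $d_0$. Its coefficients are regular sections of
$\Lambda^k$ on $U$. Indeed, near any $u_0$ they are obtained by interpolation from
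finitely many $\tau_j(\cdot,x)$ with $(u_0,x)\in T$. These coefficients have no common
zero, so they define a morphism
\[
\Phi:U\to\PP,\qquad u\mapsto[\tau_0(u,\cdot):\dots:\tau_q(u,\cdot)],
\]
with $\Phi^*\cO(1)=\Lambda^k$. Here a point $p\in\PP$ is a nonzero $(q+1)$-tuple of
forms of degree $d_0$, up to a scalar. We write $p(x)$ for its value at $x$. The
construction commutes with base change.

\subsection{Gluing the stable models}\label{sec:glue}
Assume now that $U$ is smooth and irreducible. Choose finitely many general unit
vectors $x_\alpha\in\C^{N+1}$, enough that no nonzero form of degree $d_0$ vanishes at
all of them. Since $\cM$ is proper, there are a projective manifold $Y$ and an open
set $Y^\circ\subset Y$ with a proper generically finite surjection $Y^\circ\to U$, such
that $\Phi$ extends to $Y$ and each family $(Z_u,\Theta_{u,x_\alpha})$ extends to a
stable family $\cZ_\alpha\to Y$. The varieties $\cZ_\alpha$ are normal. Put
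\[
A=\Phi^*\cO(1),\qquad Y_\alpha=\{y\in Y:\Phi(y)(x_\alpha)\ne0\},\qquad
E^a_\alpha=\iota_{x_\alpha}(g_*\cK^a).
\]
The $Y_\alpha$ cover $Y$. We regard $E^a_\alpha$ and $A$ as sheaves of rational
sections of the pull-backs of $f_*\omega_{V/U}^a$ and $\Lambda^k$. Then
$(\det E_\alpha^\nu)^k$ is generated by the $\tau_j(\cdot,x_\alpha)$, while $A$ is
generated by all the $\tau_j(\cdot,x)$. Hence
\begin{equation}\label{eq:det}
(\det E^\nu_\alpha)^k\subset A,\quad\text{with equality on }Y_\alpha .
\end{equation}

\begin{prop}\label{prop:glue}
Over $Y_\alpha$ we have $E^a_{\alpha'}\subset E^a_\alpha$ for all $\alpha'$ and all
multiples $a$ of $\nu$, and the functions $w_i/w_{x_\alpha}$ have no vertical poles on
$\cZ_\alpha$. Over $Y^\circ$, the bundle $E_\alpha^a$ is contained in the pull-back of
$f_*\omega^a_{V/U}$.
\end{prop}

\begin{proof}
Each assertion can be tested on a general curve $C$ transverse to a prime divisor of
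$Y$. The last one is then Lemma~\ref{lem:lattice}(a). For the others, let
$0\in Y_\alpha$ and let $x'$ be general. Lemma~\ref{lem:lattice}(b) gives
$E_{\alpha'}^a\subset E^a_{x'}$ for all $\alpha'$. The bundle $(\det E^\nu_{x'})^k$ is
generated by the $\tau_j(\cdot,x')$, so it is contained in
$A=(\det E_\alpha^\nu)^k$. Hence $E^\nu_\alpha=E^\nu_{x'}$.

The two stable models are therefore the closure of the same generic fibre in the same
projective bundle, with the same $\cO(1)$. This gives
$E^a_\alpha=E^a_{x'}\supset E^a_{\alpha'}$. Suppose that $e$ generates $\cO(1)$ at a
generic point of the central fibre. Then both $e/w_{x_\alpha}^{\nu/m}$ and
$e/w_{x'}^{\nu/m}$ generate the relative $\nu$-canonical sheaf there, so
$w_{x'}/w_{x_\alpha}$ is a unit. General vectors $x'$ span $\C^{N+1}$, and the
proposition follows.
\end{proof}

The graded algebras $\bigoplus_aE_\alpha^a$ thus agree on the overlaps of the
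$Y_\alpha$. So the families $\cZ_\alpha|_{Y_\alpha}$, without their boundary divisors,
glue to a family $\bar g:\bar Z\to Y$. It carries line bundles $\bar L^a$ for
$\nu\mid a$, and over a dense open set it is the pull-back of $(Z,L^a)$. The bundles
$E^a=\bar g_*\bar L^a$ satisfy
\begin{equation}\label{eq:glued}
E^a_\alpha\subset E^a,\qquad(\det E^\nu)^k=A\qquad\text{on all of }Y.
\end{equation}

\section{The uniform Schwarz lemma}\label{sec:proofA}

\subsection{Fibre integrals of stable families}
The volume of the fibres of a stable family may grow logarithmically. Any factor
vanishing on $\cB$ removes this growth.

\begin{lem}\label{lem:integral}
Let $g:(\cZ,\Theta)\to Y$ be a stable family with klt generic fibre over a smooth
irreducible variety. Give $\cK^\nu$ a continuous metric, and let
$\mu_y=|\eta|^{2/\nu}$ on $\cZ_y$, where $\eta$ is a local frame of norm one. Let $s$
be a section of a metrized line bundle on $\cZ$ which vanishes on $\cB$, and let
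$\delta>0$. Then there is a dense Zariski open set $Y'\subset Y$ such that
$\int_{\cZ_y}\|s\|^\delta\mu_y$ is bounded on $Y'\cap K$ for every compact
$K\subset Y$.
\end{lem}

\begin{proof}
We use weak toroidalization \cite[Theorem 1.1]{ADK13}. After replacing $Y$ by a
modification and pulling back the family, it gives a resolution
$\psi:\tilde Z\to\cZ$ and simple normal crossing divisors $\tilde D\subset\tilde Z$ and
$D\subset Y$ such that $(\tilde Z,\tilde D)\to(Y,D)$ is toroidal. Outside $\tilde D$,
the map $\psi$ is an open embedding and $s\neq0$. Locally the morphism is
$t_i=\prod_jz_j^{a_{ij}}$, with $\tilde D=\{\prod z_j=0\}$ and $D=\{\prod t_i=0\}$.
Here $z_1,\dots,z_b$ vanish at the point considered and the other $z_j$ are units.

The pair $(\cZ,\Theta+g^*D)$ is log canonical \cite[Theorem 4.54]{Kol23}. Let
$A_j\ge0$ be the log discrepancy of $\{z_j=0\}$ for this pair. Then
\[
\|s\|^\delta\mu_y\asymp\prod_{j\le b}|z_j|^{c_j}\cdot
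\Big|\frac{\bigwedge dz_j/z_j}{\bigwedge dt_i/t_i}\Big|^2,\qquad
c_j=2A_j+\delta\operatorname{ord}_{z_j}s\ge0 .
\]

Let $I=\{j\le b:c_j=0\}$. We claim that the columns of $(a_{ij})$ indexed by $I$ are
linearly independent. At a general point of $\{z_j=0,\ j\in I\}$ we have $s\ne0$. So
near its image, $g$ is smooth and $\Theta=0$. Since $A_j=0$ for $j\in I$, the map
\[
\psi^*\Omega^1_\cZ(\log g^*D)\to\Omega^1_{\tilde Z}(\log\tilde D)
\]
is an isomorphism at that point. The left side is generated by holomorphic forms and
the $dt_i/t_i$. So the residues of the $dt_i/t_i$ span $\C^I$, which proves the claim.

Put $v_j=-\log|z_j|$ and integrate over the arguments of the $z_j$. Up to a constant,
the contribution of our chart is at most the integral of $\exp(-\sum c_jv_j)$ over the
affine space $\{\sum_ja_{ij}v_j=-\log|t_i|\}$, restricted to $v_j\ge0$ for $j\le b$ and
to bounded $v_j$ for $j>b$. Where $\sum c_jv_j\le R$, the $v_j$ with $j\notin I$ are
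$O(1+R)$, and by the claim they determine the others. This region therefore has volume
$O((1+R)^\kappa)$, uniformly in $t$. So the contribution is bounded. Finitely many
charts cover the preimage of $K$.
\end{proof}

\subsection{The derivative bound}
We prove Theorem~\ref{thm:A}(i). It suffices to prove the following, for a family
equipped with a Hodge system.

\begin{prop}\label{prop:local}
Let $U$ be smooth and irreducible, and let $p\in\overline{\Phi(U)}$. There are a
neighbourhood $O$ of $p$ in $\PP$, a dense Zariski open set $U'\subset U$ and a
constant $C$ such that $|(\Phi\circ\gamma)'(0)|_{FS}\le C$ for every
$\gamma:\D\to U$ with $\gamma(0)\in U'\cap\Phi^{-1}(O)$.
\end{prop}

Indeed, finitely many such $O$ cover $\overline{\Phi(U)}$. So one bound holds for all
disks centred in a dense open set $U'$. Using automorphisms of $\D$ and continuity, it
holds for all disks which meet $U'$. For arbitrary $U$, apply this to a resolution of
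each irreducible component. We get the bound for all disks not contained in some
nowhere dense closed algebraic subset, since those disks lift. Noetherian induction
concludes, because the Hodge system and $\Phi$ restrict to this subset.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Choose the $x_\alpha$ of \S\ref{sec:glue} so that $p(x_\alpha)\ne0$ for \emph{every}
$\alpha$. Then the fibre $Y_p$ of $\Phi:Y\to\PP$ over $p$ lies in every $Y_\alpha$.
The classifying map of $\cZ_\alpha$ sends $Y_p$ to the single point $[p(x_\alpha)]$ of
the coarse space.

\emph{Step 1: an auxiliary section.} For $j\gg0$, the bundle
$\cK^\nu\otimes\lambda^{kj}$ is ample on the coarse space of the universal family. So
some power has a section $\sigma$ which vanishes on $\cB$, but on no component of the
fibres over the finitely many points $[p(x_\alpha)]$. Pull it back to $\cZ_\alpha$ and
apply $\iota_{x_\alpha}$. By \eqref{eq:det} and \eqref{eq:glued}, the result
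$\sigma_\alpha$ is a regular section of some $\bar L^{a'}\otimes A^{b'}$ on $\bar Z$.

Fix one of the $x_\alpha$, say $x_1$, and put $\phi_i=w_i/w_{x_1}$. Choose $j$ such
that $\tau=\tau_j(\cdot,x_1)\in H^0(Y,A)$ has no zero on $Y_p$. By
Proposition~\ref{prop:glue}, the $\phi_i$ are regular wherever
$\tau\prod\sigma_\alpha\ne0$. So a large power
$s\in H^0(\bar Z,\bar L^a\otimes A^b)$ of this product has the following properties.
\begin{itemize}
\item Over each $Y_\alpha$, it vanishes on the subset $\cB$ of $\cZ_\alpha$.
\item It vanishes on no component of any fibre over $Y_p$.
\item The sections $s\phi_i$ are regular on $\bar Z$.
\end{itemize}
The sections $s$ and $s\phi_i$ are pulled back from rational sections of
$f_*\omega_{V/U}^a\otimes\Lambda^{kb}$ on $U$, because the pairs
$(Z_u,\Theta_{u,x_\alpha})$ are defined over an open subset of $U$. These rational
sections are regular, by the last assertion of Proposition~\ref{prop:glue}.

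Give $A$ and $\Lambda$ the metrics induced by the Fubini--Study metric, and give
$\bar L^\nu$ any continuous metric. Since $|x_1|=1$ and $\bar Z$ is compact,
\begin{equation}\label{eq:phi}
1\le|\phi|\lesssim\|s\|^{-1}.
\end{equation}

\emph{Step 2: cancelling the Hodge norm.} Fix a rational $\delta\in(0,1)$ so small that
\[
\ep:=\frac{1-\delta}{k\nu}-\frac{r\delta b}{a}>0 .
\]
Let $\Sigma_c$ be defined by finitely many forms $Q_{c,i}$, all of one degree $e$,
scaled so that $|Q_{c,i}(\zeta)|\le|\zeta|^e$. Fix an integer $j_0\ge nea/\delta$ and
put
\[
G=\prod_{c=1}^n\Big(\sum_{j\ge j_0}\sum_ij^{-2}\,|Q_{c,i}(\phi)|^{1/j}\Big).
\]
Comparison with an integral shows that
$\sum_{j\ge j_0}j^{-2}t^{1/j}\asymp(1+|\log t|)^{-1}$ for $0<t\le1$. For
$t=\max_i|Q_{c,i}(\phi)|/|\phi|^e$, the \L ojasiewicz inequality gives
$1+|\log t|\asymp\ell_{\Sigma_c}([\bw])$. By \eqref{eq:J} and \eqref{eq:phi}, we get
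almost everywhere on the general fibres, with uniform constants,
\begin{equation}\label{eq:GJ}
1\lesssim G\,J(\bw)\lesssim|\phi|^{ne/j_0}\lesssim\|s\|^{-\delta/a}.
\end{equation}

\emph{Step 3: the volume form.} Let $V^r\to U$ be the $r$-fold fibre product, with
projections $\mathrm{pr}_i$. For a local basis $e_1,\dots,e_r$ of
$f_*\omega^\nu_{V/U}$, the expression
\[
S=\det(\mathrm{pr}_i^*e_j)\otimes(e_1\wedge\dots\wedge e_r)^{-1}
\in H^0(V^r,\omega^\nu_{V^r/U}\otimes\Lambda^{-1})
\]
does not depend on the basis. Measuring the factors in $\Lambda$ with the metric above,
put
\[
I(u)=\int_{X_u^r}|S|^{2(1-\delta)/\nu}\prod_{i=1}^r
\mathrm{pr}_i^*\big(|s|^{2\delta/a}G\big).
\]
When $G$ is expanded, $|s|^{2\delta/a}G$ becomes a sum of positive multiples of terms
\[
|s|^{2\delta/a-e\sum_c1/j_c}\prod_c|Q_{c,i_c}(s\phi)|^{1/j_c}.
\]
The exponents are positive and rational, and the sections are regular on $V$. We use
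this expansion to define $I$ on all of $U$. The integrand of $I$ is then a countable
sum of volume forms $|s_j|^{2/\nu_j}$, with
\[
s_j\in H^0\big(V^r,\omega_{V^r/U}^{\nu_j}\otimes\Phi^*\cO(-\ep\nu_j)\big).
\]
On a disk $\gamma$, write $\Phi\circ\gamma=[F]$. Then $I\circ\gamma$ has exactly the
form required in Proposition~\ref{prop:schwarz}, in relative dimension $nr$. It remains
to show that $I$ is bounded above on $U$, and bounded below on $U'\cap\Phi^{-1}(O)$ for
suitable $U'$ and $O$.

\emph{Step 4: the two bounds.} Let $v$ be a local frame of $\bar L^\nu$ of norm one. On
a general fibre $\bar Z_y$ put $\bar\mu_y=|v|^{2/\nu}|\bw|^{-2/m}$. By
\eqref{eq:fubini},
\begin{equation}\label{eq:I}
I(y)=\int_{\bar Z_y^r}\|S\|^{2(1-\delta)/\nu}\prod_{i=1}^r
\mathrm{pr}_i^*\big(\|s\|^{2\delta/a}\,G\,J(\bw)\,\bar\mu_y\big).
\end{equation}
We can compute $S$ with a local basis of $E^\nu$. As $(\det E^\nu)^k=A$, the function
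$\|S\|$ is continuous on the compact space $\bar Z^r$.

By \eqref{eq:GJ}, it follows that
$I(y)\lesssim\big(\int_{\bar Z_y}\|s\|^{\delta/a}\bar\mu_y\big)^r$. Over $Y_\alpha$ we
have $\bar\mu_y\le|v/w_{x_\alpha}^{\nu/m}|^{2/\nu}$, and the right side is the measure of
Lemma~\ref{lem:integral} for $\cZ_\alpha$. Cover $Y$ by compact subsets of the
$Y_\alpha$. The lemma then bounds $I$ on a dense open subset of $U$. Since $I$ is a sum
of continuous nonnegative functions, the same bound holds on all of $U$.

Now let $y_0\in Y_p$. A local basis of $E^\nu$ remains linearly independent on the dense
subset $\{s\ne0\}$ of the reduced fibre $\bar Z_{y_0}$. So this subset contains points
$z_1,\dots,z_r$ with $S(z_1,\dots,z_r)\ne0$. Near each $z_i$, the map $\bar g$ is smooth,
the form $v/w_{x_1}^{\nu/m}$ generates $\omega^\nu_{\bar Z/Y}$, and $\phi$ is bounded.
Hence
\[
\bar\mu_y=|\phi|^{-2/m}\,|v/w_{x_1}^{\nu/m}|^{2/\nu}
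\]
is a continuous positive relative volume form there. By \eqref{eq:GJ} and \eqref{eq:I},
we get $I(y)\gtrsim1$ for general $y$ near $y_0$. Since $\Phi:Y\to\PP$ is proper, this
holds for general $y$ in the preimage of a neighbourhood $O$ of $p$. Now apply
Proposition~\ref{prop:schwarz} to $(I\circ\gamma)/\sup_UI$.
\end{proof}

\subsection{Curves contracted by $\Phi$}
We prove Theorem~\ref{thm:A}(ii). We may assume that $U$ is a smooth curve and that
$\Phi$ has constant value $p$. Apply \S\ref{sec:glue} with $p(x_1)\ne0$. Then $Y_1=Y$,
and the family $\cZ_1$ maps to a single point of the coarse space. After a finite base
change, it is a product $(Z_0,\Theta_0)\times Y$, and $V$ has a semistable model
$\bar f:\bar X\to Y$.

By Proposition~\ref{prop:glue}, the poles of $\phi_i=w_i/w_{x_1}$ are bounded by
$m\Theta_0\times Y$. Since $Y$ is complete, the $\phi_i$ are functions on $Z_0$ alone.
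Let $\nu\mid a$, and let $(\eta_j)$ be a basis of $H^0(Z_0,\cK^a)$. By
\eqref{eq:fubini}, uniformly for general $y\in Y$ and $c_j\in\C$,
\[
\int_{X_y}\Big|\sum c_j\,\iota_{x_1}\eta_j\Big|^{2/a}
=\int_{Z_0}\Big|\sum c_j\eta_j\Big|^{2/a}|\phi|^{-2/m}J(\bw)
\gtrsim\max_j|c_j|^{2/a}.
\]
For a local section of $\bar f_*\omega^a_{\bar X/Y}$, the integral on the left is
$O(|\log|t||^n)$ in a local parameter $t$. So its coefficients $c_j$ have no poles. Thus
$\bar f_*\omega^a_{\bar X/Y}$ embeds in a trivial bundle whenever $\nu\mid a$.

Suppose that some $\bar f_*\omega^b_{\bar X/Y}$ had positive degree. The first step of
its Harder--Narasimhan filtration would be ample. Its $\nu$-th symmetric power would map
nontrivially to $\bar f_*\omega_{\bar X/Y}^{b\nu}$, which is impossible. On the other
hand, the geometric generic fibre has a good minimal model. So Kawamata's theorem
\cite[Theorem 1.1]{Kaw85} gives $b>0$ with
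$\kappa(\det\bar f_*\omega^b_{\bar X/Y})\ge\operatorname{Var}(\bar f)$. Hence
$\operatorname{Var}(\bar f)=0$, and the general fibres are birational to each other.
This completes the proof of Theorem~\ref{thm:A}.\qed

\section{Hyperbolic embeddability of moduli spaces}\label{sec:emb}

\begin{proof}[Proof of Theorems~\ref{thm:B} and~\ref{thm:D}]
We may assume that $U$ is connected. We first show that $\Phi$ is quasi-finite. For
Theorem~\ref{thm:D} this is immediate from Theorem~\ref{thm:A}(ii).

For Theorem~\ref{thm:B}, a curve contracted by $\Phi$ would give uncountably many $u$ for
which $X_u$ is birational to a fixed fibre $X_0$. Birational maps between minimal
manifolds are isomorphisms in codimension one. So they identify the Picard groups and the
N\'eron--Severi groups. Fix such a map for each $u$. As $\mathrm{NS}(X_0)$ is countable,
uncountably many of the $\cL_u$ have the same class in it. For two such points $u,u'$, the
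map $X_u\dashrightarrow X_{u'}$ carries an ample class to an ample class. It is therefore
an isomorphism, and it preserves the numerical class of the polarization. This contradicts
the quasi-finiteness of $U\to P_h$.

By Zariski's main theorem, $\Phi$ factors as a dense open embedding $U\subset\bar U$
followed by a finite morphism $\bar\Phi:\bar U\to\PP$. In particular $\bar U$ is
projective. Let $p\ne p'$ be points of $\bar U$. Choose a closed neighbourhood $O$ of $p$
which does not contain $p'$ and whose boundary misses the finite set
$\bar\Phi^{-1}(\bar\Phi(p))$. Then $\bar\Phi(\partial O)$ is at some distance $2\eta>0$
from $\bar\Phi(p)$.

Consider a chain of holomorphic disks in $U$ joining a point close to $p$ to a point
outside $O$. The images of the geodesic segments in these disks form a path which meets
$\partial O$. So the image of this path under $\Phi$ has length at least $\eta$. By
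Theorem~\ref{thm:A}(i), the chain has length at least $\eta/C$ for the Poincar\'e metric
$|dt|/(1-|t|^2)$. Hence $U$ is hyperbolically embedded in $\bar U$.
\end{proof}

\end{document}
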